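\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{disclaimer}{Disclaimer}
\numberwithin{equation}{section}

\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}

\title[A proper dg algebra without resolutions]{A proper dg algebra \\ without categorical resolutions}
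\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every field we construct a dg algebra, with cohomology of total dimension at most twenty, that has no categorical resolution, even if the resolution is not required to be proper. Its perfect complexes cannot be built in a bounded number of steps from any module with finite dimensional cohomology, so it embeds in no regular proper dg category either. We also show that a regular proper dg algebra is smooth as soon as it is glued from subcategories of smooth ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This note has two aims. The first is to show that a \emph{proper} noncommutative scheme, that is, a dg algebra with finite dimensional total cohomology, can behave like a space of infinite dimension. This answers in the negative the question of whether every proper dg algebra has a \emph{categorical resolution} in the sense of Lunts \cite{Lunts}. The second is to show that the finiteness property which fails in the example is exactly what separates regular proper dg algebras from smooth ones.

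Recall that a categorical resolution of $A$ consists of a smooth dg algebra $B$ and a bimodule inducing a fully faithful functor $\Perf(A)\to D(B)$. It is not required that $B$ be proper, or that the functor land in $\Perf(B)$.

\begin{introthm}[Theorem~\ref{thm:main}]\label{intro:A}
Let $k$ be any field. There is a dg $k$-algebra $A$, defined over the prime field and with $\dim_k H^\ast(A)\leq 20$, such that the following hold.
\begin{enumerate}
\item $A$ has no categorical resolution.
\item If $G\in D(A)$ has finite dimensional cohomology, then $\Perf(A)\not\subseteq\overline{\langle G\rangle}_n$ for all $n$. If $k$ is uncountable, the same holds when $G$ has cohomology of countable dimension.
\end{enumerate}
\end{introthm}

Here $\overline{\langle G\rangle}_n$ consists of the objects built from $G$ by shifts, coproducts, summands and at most $n-1$ cones.

\begin{introcor}[Corollaries~\ref{cor:regular} and~\ref{cor:subquotient}]
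For this algebra, $\Perf(A)$ admits no fully faithful dg functor to a proper dg category with a strong generator. Nor does it admit a finite filtration by thick subcategories, each generated by one object, whose successive quotients embed in smooth dg categories.
\end{introcor}

In Section~\ref{sec:variations} we give Calabi--Yau examples with the same properties. We then turn to the question, arising from \cite{Orlov16}, of whether a regular proper dg algebra over a perfect field is smooth. An \emph{external product} is a bimodule $N\otimes_k M$, where $N$ and $M$ are one-sided modules of arbitrary size.

\begin{introthm}[Theorem~\ref{thm:smooth} and Corollary~\ref{cor:smooth}]\label{intro:C}
A proper dg algebra $B$ is smooth if and only if $\Perf(B)$ has a strong generator and the diagonal bimodule is finitely built from external products. The last condition holds whenever $\Perf(B)$ has a filtration as in the corollary above.
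\end{introthm}

The proof of Theorem~\ref{intro:A} has two ingredients:
\begin{itemize}
\item a measure of dimension, namely the length of non-zero products of Kodaira--Spencer classes in families of perfect complexes, and
\item a way of storing the infinitely many generators of a free resolution of $k[x_1,x_2,\dots]$ in a single generator, whose differential is a power series.
\end{itemize}
The first adapts the arguments by which Rouquier \cite{Rouquier} and Oppermann \cite{Oppermann} bound dimensions of triangulated categories from below. The second uses a homogeneous form of the relations $a_ib_j=\delta_{ij}$ of Leavitt and Cohn \cite{Cohn}. It is in the spirit of the `affinization' of countably generated algebras, see e.g.\ \cite{Bell}. The algebra $A$ is then obtained by Koszul duality.

Let us place this among earlier results. Separated schemes of finite type over a perfect field have categorical resolutions \cite{Lunts}, and their derived categories are built in finitely many steps from one bounded coherent complex \cite{Rouquier}. The latter statement was extended far beyond this setting in \cite{Neeman,Aoki}. Smooth and proper resolutions exist for proper schemes in characteristic zero \cite{KL}. Over perfect fields they also exist for finite dimensional dg algebras \cite{Orlov20} and for proper connective dg algebras \cite{RS}, and for these two classes regularity is known to imply smoothness.

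The closest result to ours is due to Efimov \cite{Efimov}. Answering a question of Orlov, he constructed a proper dg algebra in characteristic zero that embeds in no smooth \emph{and proper} dg category. His obstruction comes from the degeneration of the Hodge-to-de Rham spectral sequence, so it needs the ambient category to be both smooth and proper. Ours applies to all smooth ambient categories and to all regular proper ones, in every characteristic.

The note is organized as follows. Section~\ref{sec:reminders} fixes notation. Section~\ref{sec:families} shows how families of perfect complexes obstruct resolutions and strong generation. The algebra is constructed in Section~\ref{sec:construction} and its families in Section~\ref{sec:main}. Section~\ref{sec:variations} contains the complements.

\begin{disclaimer}
We do not decide whether every regular proper dg algebra over a perfect field is smooth. Theorem~\ref{intro:C} reduces this to a property of the diagonal. Our example shows that properness alone does not imply that property, but the example is not regular.
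\end{disclaimer}

\section{Differential graded reminders}\label{sec:reminders}

Throughout, $k$ is a field, gradings are cohomological and $(-)^\ast$ is the $k$-linear dual. Modules are right modules unless stated otherwise, and tensor products over dg algebras are derived. For a field extension $K/k$ we put $A_K:=A\otimes_kK$. A dg algebra $A$ is \textbf{proper} if $\dim_kH^\ast(A)<\infty$. It is \textbf{smooth} if $A$ is perfect over $A^e:=A^{\mathrm{op}}\otimes_kA$.

We use the notation for generation from \cite{BVdB,Rouquier}. For a class $\mathsf S$ of objects in a triangulated category, $\langle\mathsf S\rangle_1$ is its closure under shifts, finite coproducts and summands. The class $\langle \mathsf S\rangle_{n+1}$ consists of the summands of extensions of an object of $\langle\mathsf S\rangle_1$ by one of $\langle\mathsf S\rangle_n$, and $\langle\mathsf S\rangle:=\bigcup_n\langle\mathsf S\rangle_n$. Allowing all small coproducts gives $\overline{\langle\mathsf S\rangle}_n$. An object $G$ is a \textbf{strong generator} if some $\langle G\rangle_n$ is the whole category. We call $A$ \textbf{regular} if $\Perf(A)$ has a strong generator, or equivalently if $\Perf(A)=\langle A\rangle_m$ for some $m$.

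The following form of the ghost lemma is standard, see \cite[\S4]{Rouquier}.

\begin{lemma}\label{lem:ghost}
Let $H_0\to H_1\to\dots\to H_n$ be natural transformations of homological functors from a triangulated category to abelian groups. If each of them vanishes on $\langle\mathsf S\rangle_1$, then their composite vanishes on $\langle\mathsf S\rangle_n$. The same holds with $\overline{\langle\mathsf S\rangle}_1$ and $\overline{\langle\mathsf S\rangle}_n$.
\end{lemma}

\begin{proof}
Let $Y'\to Y\to Y''$ be a triangle with $Y'\in\langle\mathsf S\rangle_{n-1}$ and $Y''\in\langle\mathsf S\rangle_1$. The image of $H_0(Y)\to H_1(Y)$ dies in $H_1(Y'')$. Hence it comes from $H_1(Y')$, and by induction it dies in $H_n(Y)$. Vanishing passes to summands. The second case is identical.
\end{proof}

\begin{definition}
Let $\mathsf E_A\subseteq D(A^e)$ be the class of \textbf{external products} $N\otimes_kM$, where $N$ is any left and $M$ any right dg $A$-module. We say that $A$ has an \textbf{externally built diagonal} if $A\in\langle\mathsf E_A\rangle$.
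\end{definition}

A smooth dg algebra has an externally built diagonal, since $A\in\langle A\otimes_kA\rangle$.

\begin{definition}[\cite{Lunts}]
A \textbf{categorical resolution} of $A$ is a smooth dg algebra $B$ together with $X\in D(A^{\mathrm{op}}\otimes_kB)$ such that $-\otimes_AX$ is fully faithful on $\Perf(A)$. Equivalently, $A\to\RHom_B(X,X)$ is a quasi-isomorphism.
\end{definition}

Next, let $C=k\oplus\overline C$ be a conilpotent dg coalgebra. Its \textbf{cobar construction} $\Omega C$ is the tensor algebra on $\overline C[-1]$, with the differential induced by the differential and the comultiplication of $C$. A right dg $C$-comodule $N$ gives a dg $\Omega C$-module $N\otimes^\tau\Omega C$. This is $N\otimes_k\Omega C$ with its differential twisted by the reduced coaction. The construction is functorial and exact in $N$, and the twist is zero if the coaction is trivial. Similarly, $U:=\Omega C\otimes^\tau C$ is a left dg $\Omega C$-module and a right dg $C$-comodule. We need one fact from Koszul duality \cite[\S6]{Positselski}: the natural map of dg comodules
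\begin{equation}\label{eq:koszul}
N\longrightarrow N\otimes^\tau\Omega C\otimes^\tau C
\end{equation}
is a quasi-isomorphism.

Lastly, we recall the minimal free resolution of a polynomial ring. For disjoint finite sets $I,J$ of positive integers put
\[
\sigma(I,J):=(-1)^{|I|+\#\{(i,j)\in I\times J\,\mid\, i>j\}}.
\]
Let $\Gamma_n$ be the free graded algebra on generators $x_S$ of degree $1-|S|$, indexed by the non-empty subsets $S\subseteq\{1,\dots,n\}$, with
\begin{equation}\label{eq:gamma}
dx_S=\sum_{S=I\sqcup J}\sigma(I,J)\,x_Ix_J .
\end{equation}
Such sums always run over ordered pairs of non-empty sets. Applying the Leibniz rule to the right hand side gives each word $x_Ix_Jx_L$ twice, with opposite signs. So $d^2x_S=0$ is a formal consequence of \eqref{eq:gamma}. The dg algebra $\Gamma_n$ is the cobar construction of the exterior coalgebra. Since polynomial rings are Koszul over any field, the map
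\[
\Gamma_n\to k[x_1,\dots,x_n],\qquad x_{\{i\}}\mapsto x_i,\quad x_S\mapsto0\ \text{ for }|S|\geq2,
\]
is a quasi-isomorphism \cite[Chapter 3]{LV}.

\section{Families of perfect complexes}\label{sec:families}

Fix $n\geq1$ and let $T:=k[\lambda_1,\dots,\lambda_n]$. By a \textbf{point} we mean a $k$-algebra map $p\colon T\to K$ to a field. We write $K_p$ for $K$ viewed as a $T_K$-module through $p$. Let $W_i$ be the $T_K$-module $K[\epsilon]/(\epsilon^2)$ on which $\lambda_j$ acts as $p(\lambda_j)+\delta_{ij}\epsilon$. The extension
\begin{equation}\label{eq:jet}
0\to K_p\to W_i\to K_p\to0
\end{equation}
defines a morphism $\xi_i\colon K_p\to K_p[1]$ in $D(T_K)$.

\begin{definition}
Let $A$ be a dg algebra and $\mathcal M\in D(A\otimes_kT)$. The \textbf{fibre} of $\mathcal M$ at $p$ is $\mathcal M_p:=\mathcal M\otimes_TK_p\in D(A_K)$. Its \textbf{Kodaira--Spencer classes} are the morphisms
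\[
\theta_i:=\mathcal M\otimes_T\xi_i\colon\mathcal M_p\to\mathcal M_p[1].
\]
We call $\mathcal M$ \textbf{non-degenerate} if $\theta_1\cdots\theta_n\neq0$ in $D(A_K)$ at every point $p$. We say that $A$ has \textbf{unbounded families} if, for every $n$, there is a non-degenerate object of $\Perf(A\otimes_kk[\lambda_1,\dots,\lambda_n])$.
\end{definition}

\begin{remark}\label{rmk:functorial}
Fibres and Kodaira--Spencer classes commute with $-\otimes_AX$ for any $A$-$B$-bimodule $X$, and in particular with restriction of scalars. Hence, if $\mathcal M\otimes_AX$ is non-degenerate, then so is $\mathcal M$.
\end{remark}

All our families will be compared with the following one.

\begin{example}\label{ex:model}
Let $P=k[t,x_1,\dots,x_n]$, let $e_1,\dots,e_n\geq0$ and let $r>e:=e_1+\dots+e_n$. Put $V=k[t]/(t^r)$, and let $x_i$ act on $V\otimes_kT$ as $t^{e_i}\lambda_i$. We claim that this $P\otimes_kT$-module is non-degenerate.

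Given a point $p$, use the coordinates $t$ and $x_i':=x_i-p(\lambda_i)t^{e_i}$ on $P_K$. The $x_i'$ act as zero on the fibre $V_K$, so the K\"unneth formula gives
\[
\Ext^\ast_{P_K}(V_K,V_K)\cong\Ext^\ast_{K[t]}(V_K,V_K)\otimes_K\textstyle\bigwedge(\eta_1,\dots,\eta_n).
\]
Here $\eta_i$ is the class of the self-extension $V_K[\epsilon]/(\epsilon^2)$ on which $x_j'$ acts as $\delta_{ij}\epsilon$. On the extension defining $\theta_i$, the element $x_j'$ acts as $\delta_{ij}t^{e_i}\epsilon$. Thus $\theta_i=t^{e_i}\eta_i$, and $\theta_1\cdots\theta_n=t^e\eta_1\cdots\eta_n$. This is non-zero because $r>e$.
\end{example}

On the other hand, Kodaira--Spencer classes of complexes of vector spaces vanish generically.

\begin{lemma}\label{lem:flat}
Let $Q\in D(T)$ and let $\mathfrak p$ be a prime such that $H^\ast(Q)_{\mathfrak p}$ is flat over $T_{\mathfrak p}$. Then $W\mapsto H^\ast(Q\otimes_TW)$ is an exact functor on $T_{\mathfrak p}$-modules. In particular, if $p\colon T\to K$ has kernel $\mathfrak p$, then each $Q\otimes_T\xi_i$ is zero in $D(K)$.
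\end{lemma}

\begin{proof}
The K\"unneth spectral sequence converges, as $T$ has finite global dimension. By flatness it gives $H^\ast(Q\otimes_TW)\cong H^\ast(Q)_{\mathfrak p}\otimes_{T_{\mathfrak p}}W$, which is exact in $W$. Applied to \eqref{eq:jet}, this shows that $Q\otimes_T\xi_i$ is zero on cohomology, and hence zero in $D(K)$.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $B$ be a dg algebra with $B\in\langle\mathsf E_B\rangle_n$, and let $p$ be the inclusion of $T$ in its field of fractions $K$. Then $\theta_1\cdots\theta_n$ vanishes on $\mathcal Y_p$ for every $\mathcal Y\in D(B\otimes_kT)$.
\end{lemma}

\begin{proof}
Consider the exact functor $D(B^e)\to D(B_K)$ given by $\Phi\mapsto(\mathcal Y\otimes_B\Phi)_p$. Each $\theta_i$ is a natural transformation from this functor to its shift. For $\Phi=N\otimes_kM$ it equals $(Q\otimes_T\xi_i)\otimes_kM$, where $Q=\mathcal Y\otimes_BN$. This is zero by Lemma~\ref{lem:flat}, as every module over $T_{(0)}=K$ is flat. Now apply Lemma~\ref{lem:ghost} to the functors
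\[
H_j(\Phi)=\Hom_{D(B_K)}\big(\mathcal Y_p,(\mathcal Y\otimes_B\Phi)_p[j]\big),
\]
take $\Phi=B$, and evaluate at the identity of $\mathcal Y_p$.
\end{proof}

The bimodule in a categorical resolution need not be compact over $B$, so full faithfulness may be lost under a field extension. For proper algebras, faithfulness is not lost.

\begin{lemma}\label{lem:faithful}
Let $A$ be proper, and let $X\in D(A^{\mathrm{op}}\otimes_kB)$ be such that $A\to\RHom_B(X,X)$ is a quasi-isomorphism. Then $-\otimes_AX\colon\Perf(A_K)\to D(B_K)$ is faithful for every field extension $K/k$.
\end{lemma}

\begin{proof}
Put $Z:=\RHom_{B_K}(X_K,X_K)=\RHom_B(X,X\otimes_kK)$. For perfect $A_K$-modules $M$ and $M'$, the map induced by the functor on derived Hom complexes is
\[
M'\otimes_{A_K}A_K\otimes_{A_K}M^\vee\longrightarrow M'\otimes_{A_K}Z\otimes_{A_K}M^\vee,
\]
where $M^\vee=\RHom_{A_K}(M,A_K)$. So it suffices to show that $A_K\to Z$ is a split monomorphism in $D(A^e\otimes_kK)$.

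Choose a non-zero $K$-linear map $\iota\colon K\to K^\ast=\Hom_k(K,k)$. It induces a map $X\otimes_kK\to\Hom_k(K,X)$, and hence a map
\[
Z\to\RHom_B(X,\Hom_k(K,X))\cong\Hom_k(K,A)\cong A\otimes_kK^\ast .
\]
The last isomorphism uses that $A$ is proper. The composite $A\otimes_kK\to A\otimes_kK^\ast$ is $A\otimes\iota$, and $\iota$ has a $K$-linear retraction.
\end{proof}

We arrive at the two obstructions.

\begin{proposition}\label{prop:noresolution}
Let $A$ be a proper dg algebra with unbounded families, and let $B$ have an externally built diagonal. Then no bimodule induces a fully faithful functor $\Perf(A)\to D(B)$. In particular, $A$ has no categorical resolution and its own diagonal is not externally built.
\end{proposition}

\begin{proof}
Suppose $X$ is such a bimodule, and choose $n$ with $B\in\langle\mathsf E_B\rangle_n$. Let $\mathcal M\in\Perf(A\otimes_kT)$ be non-degenerate and let $p$ be the generic point of $T$. By Lemma~\ref{lem:faithful}, the product $\theta_1\cdots\theta_n$ is non-zero on $(\mathcal M\otimes_AX)_p$. This contradicts Lemma~\ref{lem:generic}. For the last claim take $B=X=A$.
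\end{proof}

\begin{proposition}\label{prop:nogenerator}
Let $A$ be a dg algebra with unbounded families and let $G\in D(A)$. Assume that $H^\ast(G)$ is finite dimensional, or that it has countable dimension and $k$ is uncountable. Then $\Perf(A)\not\subseteq\overline{\langle G\rangle}_n$ for all $n$.
\end{proposition}

\begin{proof}
Suppose $\Perf(A)\subseteq\overline{\langle G\rangle}_n$. Let $\mathcal M\in\Perf(A\otimes_kT)$ be non-degenerate, let $\mathcal M^\vee$ be its dual over $A\otimes_kT$, and put $Q:=G\otimes_A\mathcal M^\vee\in D(T)$. Then $Q\in\langle G\otimes_kT\rangle$, so $H^\ast(Q)$ is finitely generated over $T$ in the first case and countably generated in the second.

We first arrange that $H^\ast(Q)$ is flat at a rational point $p\colon T\to k$. A finitely generated module is free on a dense open subset of $\mathbb A^n$, and a countably generated module is an increasing union of finitely generated ones. So such a point exists in the second case, and also in the first case if $k$ is infinite. If $k$ is finite, such a point exists over a finite extension $L$. As $L/k$ is separable, any $M\in\Perf(A_L)$ is a summand of $M\otimes_kL$, and $M$ is perfect over $A$. Thus $\Perf(A_L)\subseteq\overline{\langle G_L\rangle}_n$, and we may replace $k$ by $L$.

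For a finite dimensional $T$-module $W$ there is a natural isomorphism
\[
\RHom_A(\mathcal M\otimes_TW,G)\cong Q\otimes_TW^\ast .
\]
Applying Lemma~\ref{lem:flat} to the dual of \eqref{eq:jet}, we see that composition with $\theta_i$ is zero on $\Hom(\mathcal M_p,G[j])$ for all $j$. Since $\mathcal M_p$ is compact, it is zero on $\Hom(\mathcal M_p,Y)$ for all $Y\in\overline{\langle G\rangle}_1$. By Lemma~\ref{lem:ghost}, composition with $\theta_1\cdots\theta_n$ kills every map from $\mathcal M_p$ to an object of $\overline{\langle G\rangle}_n$. It therefore kills the identity of $\mathcal M_p$, contrary to non-degeneracy.
\end{proof}

\section{Many cells in one generator}\label{sec:construction}

Let $R^\natural$ be the graded algebra over the central polynomial ring $k[t]$ with presentation
\[
R^\natural:=k[t]\langle a_0,a_1,b_0,b_1,z\rangle\big/\big(a_ib_j-\delta_{ij}t\mid i,j\in\{0,1\}\big).
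\]
Besides the cohomological degree it has a second grading, called the \textbf{weight}:
\[
\begin{array}{c|cccccc}
 & t&a_0&a_1&b_0&b_1&z\\ \hline
\text{degree}&0&0&-1&0&1&1\\
\text{weight}&2&1&1&1&1&1
\end{array}
\]
The words $a_ib_j$ do not overlap one another. By the diamond lemma \cite{Bergman}, $R^\natural$ is therefore a free $k[t]$-module on the \textbf{reduced words}, i.e.\ the words in $a_0,a_1,b_0,b_1,z$ with no subword $a_ib_j$. Each weight space of $R^\natural$ is finite dimensional.

\begin{lemma}\label{lem:tor}
The total dimension of $\Tor^{R^\natural}_\ast(k,k)$ is at most $20$.
\end{lemma}

\begin{proof}
The reduced words form a basis of the monomial algebra $\Lambda:=R^\natural/(t)$. A reduced word times a generator is zero in $\Lambda$ exactly when the word ends in some $a_i$ and the generator is some $b_j$. Moreover, right multiplication by $a_i$ is injective on $\Lambda$. Ignoring shifts, this gives a free resolution of left modules
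\[
0\to\Lambda^4\to\Lambda^5\to\Lambda\to k\to0 .
\]
As $t$ is a central non-zero-divisor, $\Tor_\ast^{R^\natural}(k,\Lambda)$ has dimension $2$. Hence $\Tor^{R^\natural}_\ast(k,k)$ has dimension at most $2(4+5+1)$.
\end{proof}

Let $R$ be the completion of $R^\natural$ with respect to weight, taken in each cohomological degree separately. Write $F^wR$ for the ideal of series all of whose terms have weight at least $w$. The element $t$ is still a central non-zero-divisor in $R$.

For a non-empty finite set $S$ of positive integers, put $\nu(S):=\sum_{i\in S}2^i$ and $\ell(S):=\nu(S)+|S|$, and define
\[
\alpha_S:=a_1^{|S|}a_0^{\nu(S)},\qquad\beta_S:=b_0^{\nu(S)}b_1^{|S|},\qquad y_S:=\alpha_Sz .
\]
These elements have degrees $-|S|$, $|S|$ and $1-|S|$. They satisfy
\begin{equation}\label{eq:orthogonal}
\alpha_S\beta_{S'}=\begin{cases}t^{\ell(S)}&\text{if }S=S',\\0&\text{otherwise.}\end{cases}
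\end{equation}
Indeed, if $S\neq S'$ then $\nu(S)\neq\nu(S')$, and cancelling the factors $a_0b_0$ in the middle exposes either $a_1b_0$ or $a_0b_1$.

The function $\ell$ is additive on disjoint unions and takes values at least $3$. So $\ell(I)\ell(J)\geq\ell(S)$ whenever $S=I\sqcup J$, and we may define
\[
f_S:=\sum_{S=I\sqcup J}\sigma(I,J)\,t^{\ell(I)\ell(J)-\ell(S)}\,y_Iy_J\in R^\natural .
\]
This element has degree $2-|S|$, and it is zero if $|S|=1$.

\begin{definition}
Let $d$ be the continuous $k[t]$-linear derivation of $R$ of degree one with
\[
da_i=db_i=0,\qquad dz=\sum_S(-1)^{|S|}\beta_Sf_S .
\]
\end{definition}

The series converges, since $\beta_S$ has weight $\ell(S)$ and only finitely many $S$ have a given value of $\ell$. All its terms have degree $2$. The derivation is well defined because $z$ does not occur in the relations. Every term of $dz$ has weight at least $2$, so
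\begin{equation}\label{eq:raises}
d(F^wR)\subseteq F^{w+1}R .
\end{equation}

\begin{lemma}\label{lem:square}
We have $d^2=0$. Moreover, for every $n$ there are an integer $c\geq0$ and a $k[t]$-linear map of dg algebras $\psi\colon k[t]\otimes_k\Gamma_n\to R$ that sends $x_{\{i\}}$ to $t^cy_{\{i\}}$ and each $x_S$ to a power of $t$ times $y_S$.
\end{lemma}

\begin{proof}
By \eqref{eq:orthogonal},
\[
dy_S=(-1)^{|S|}\alpha_S\,dz=t^{\ell(S)}f_S=\sum_{S=I\sqcup J}\sigma(I,J)\,t^{\ell(I)\ell(J)}y_Iy_J .
\]
Let $q(S)$ be the sum of $\ell(\{i\})\ell(\{j\})$ over all $i<j$ in $S$. Then
\[
q(I\sqcup J)=q(I)+q(J)+\ell(I)\ell(J).
\]
Hence the elements $t^{-q(S)}y_S$ of $R[t^{-1}]$ satisfy the equations \eqref{eq:gamma}. It follows that $d^2y_S=0$, that is, $t^{\ell(S)}df_S=0$. So $df_S=0$, and therefore $d^2z=0$. As $d^2$ is a continuous derivation that kills all generators, it vanishes.

For the second claim put $c=q(\{1,\dots,n\})$ and $\psi(x_S)=t^{c|S|-q(S)}y_S$. The exponents are non-negative. The equations \eqref{eq:gamma} still hold, because $|S|$ is additive.
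\end{proof}

Let $C:=\bigcup_w(R/F^wR)^\ast$ be the continuous dual of $R$. It is a dg coalgebra, and it is conilpotent since $F^1R$ is nilpotent modulo each $F^wR$. Right dg $C$-comodules are the same as left dg $R$-modules in which every element is killed by some $F^wR$.

\begin{definition}\label{def:A}
Put $A:=\Omega C$.
\end{definition}

All structure constants are integers, so $A$ is defined over the prime field.

\begin{proposition}\label{prop:proper}
The dg algebra $A$ is proper, with $\dim_kH^\ast(A)\leq20$.
\end{proposition}

\begin{proof}
As a graded coalgebra, $C$ is the direct sum of the duals of the weight spaces of $R^\natural$. So $A$ is the direct sum of its weight spaces, each of which is finite dimensional. The part of the differential of $A$ coming from the comultiplication preserves weight. The part coming from $d$ strictly lowers it, by \eqref{eq:raises}.

Thus the elements of weight at most $w$ form subcomplexes $A_{\leq w}$, which exhaust $A$ and vanish for $w<0$. The quotient $A_{\leq w}/A_{\leq w-1}$ is dual to the weight $w$ part of the bar complex of $R^\natural$. By Lemma~\ref{lem:tor} and the long exact sequences, $\dim_kH^\ast(A_{\leq w})\leq20$ for every $w$. The same bound then holds for the colimit.
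\end{proof}

\section{Infinite dimensionality}\label{sec:main}

In this section $A$ is the algebra of Definition~\ref{def:A}.

\begin{proposition}\label{prop:families}
The dg algebra $A$ has unbounded families.
\end{proposition}

\begin{proof}
Fix $n$, and let $c$ and $\psi$ be as in Lemma~\ref{lem:square}. Put $e_i:=c+\ell(\{i\})$ and choose $r>e_1+\dots+e_n$. Let $E\subseteq R^\natural$ be the subalgebra generated by $t$, the $a_i$ and the $b_i$. Let $\overline E$ be its quotient by the ideal of elements of weight at least $2r$.

We start with a family of $R$-modules. Define a map of graded algebras
\[
\varphi\colon R\to\overline E\otimes_kT,\qquad\varphi(z)=\sum_{i=1}^n\lambda_i\beta_{\{i\}},
\]
extending the projection $E\to\overline E$. It does not lower weights, so it is defined on the completion and kills $F^{2r}R$. By \eqref{eq:orthogonal},
\begin{equation}\label{eq:values}
\varphi(y_{\{i\}})=\lambda_it^{\ell(\{i\})}\ \text{ for }i\leq n,\qquad\varphi(y_S)=0\ \text{ for all other }S .
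\end{equation}
If $|S|\geq3$, every term of $f_S$ contains some $y_I$ with $|I|\geq2$. If $S=\{i,j\}$, then $f_S$ is, up to sign, a power of $t$ times the commutator of $y_{\{i\}}$ and $y_{\{j\}}$, and the images of these two elements are central. So $\varphi(f_S)=0$ for all $S$, and hence $\varphi\circ d=0$. Therefore
\[
N:=\overline E\otimes_kT,
\]
with zero differential, is a left dg $R$-module killed by $F^{2r}R$. In other words, it is a dg $C$-comodule with a commuting action of $T$.

Now put $\mathcal M:=N\otimes^\tau A$, a dg $A\otimes_kT$-module. The weight filtration of $\overline E$ induces a finite filtration of $N$. Its quotients are finitely generated free graded $T$-modules with trivial coaction. Thus $\mathcal M$ has a finite filtration whose quotients are finite sums of shifts of $A\otimes_kT$. In particular $\mathcal M$ is perfect and semi-free.

It remains to show that $\mathcal M$ is non-degenerate. By \eqref{eq:koszul} and naturality, $\mathcal M\otimes_AU$ is quasi-isomorphic to $N$, compatibly with the actions of $R$ and $T$. By Remark~\ref{rmk:functorial}, it suffices to show that $N$ becomes non-degenerate after restriction along $\psi$.

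By \eqref{eq:values}, the composite $\varphi\psi$ factors through the quasi-isomorphism
\[
k[t]\otimes_k\Gamma_n\to P=k[t,x_1,\dots,x_n],
\]
with $x_i$ acting on $N$ as $t^{e_i}\lambda_i$. Restriction along this quasi-isomorphism is an equivalence of derived categories after any field extension. So we may regard $N$ as a $P\otimes_kT$-module. The basis of reduced words shows that $k[t]/(t^r)\cdot1$ is a direct summand of the $k[t]$-module $\overline E$. Hence the non-degenerate module of Example~\ref{ex:model} is a direct summand of $N$, and we are done.
\end{proof}

\begin{theorem}\label{thm:main}
Over any field $k$, the dg algebra $A$ satisfies $\dim_kH^\ast(A)\leq20$ and has the following properties.
\begin{enumerate}
\item It has no categorical resolution, and its diagonal is not externally built.
\item Let $G\in D(A)$ have finite dimensional cohomology, or cohomology of countable dimension if $k$ is uncountable. Then $\Perf(A)\not\subseteq\overline{\langle G\rangle}_n$ for all $n$.
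\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:proper} and~\ref{prop:families}, we may apply Propositions~\ref{prop:noresolution} and~\ref{prop:nogenerator}.
\end{proof}

Asking for a regular ambient category in place of a smooth one does not help.

\begin{corollary}\label{cor:regular}
Let $B$ be a regular dg algebra. Assume that $B$ is proper, or that $H^\ast(B)$ has countable dimension and $k$ is uncountable. Then there is no fully faithful dg functor $\Perf(A)\to\Perf(B)$.
\end{corollary}

\begin{proof}
Suppose there is one, and let $X$ be the image of $A$. The exact functor
\[
\RHom_B(X,-)\colon\Perf(B)\to D(A)
\]
sends the image of $M\in\Perf(A)$ back to $M$. So if $\Perf(B)=\langle B\rangle_n$, then $\Perf(A)\subseteq\langle G\rangle_n$ for $G=\RHom_B(X,B)$. As $X$ is perfect, $H^\ast(G)$ has finite, respectively countable, dimension. This contradicts Theorem~\ref{thm:main}.
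\end{proof}

\section{Variations and complements}\label{sec:variations}

\subsection{Calabi--Yau versions}

The phenomenon persists in the presence of Serre duality.

\begin{corollary}
For every integer $m$ there is a proper dg algebra $A'$ with an isomorphism $(A')^\ast\cong A'[m]$ in the derived category of bimodules, for which properties \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:main} hold.
\end{corollary}

\begin{proof}
Take the trivial square-zero extension $A':=A\oplus A^\ast[-m]$. Its canonical invariant pairing gives a bimodule map $A'[m]\to(A')^\ast$, which is a quasi-isomorphism as $A$ is proper. The composite $A\to A'\to A$ is the identity. So, by Remark~\ref{rmk:functorial}, $\mathcal M\otimes_AA'$ is non-degenerate whenever $\mathcal M$ is. Thus $A'$ has unbounded families, and Propositions~\ref{prop:noresolution} and~\ref{prop:nogenerator} apply.
\end{proof}

\subsection{Gluing}

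Unlike smoothness, having an externally built diagonal passes to subcategories and can be checked on strata.

Let $B$ be a dg algebra, let $Y\in\Perf(B)$, and put $B':=\RHom_B(Y,Y)$ and $Y^\vee:=\RHom_B(Y,B)$. Recall from \cite{Drinfeld,NS} that, after replacing $B$ by a quasi-isomorphic dg algebra, there is a map $B\to B''$ with the following properties. The category $\Perf(B'')$ is the idempotent completion of $\Perf(B)/\langle Y\rangle$, the multiplication $B''\otimes_BB''\to B''$ is a quasi-isomorphism, and there is a triangle of $B$-bimodules
\begin{equation}\label{eq:triangle}
Y^\vee\otimes_{B'}Y\to B\to B''\to(Y^\vee\otimes_{B'}Y)[1].
\end{equation}

\begin{proposition}\label{prop:gluing}
The dg algebra $B$ has an externally built diagonal if and only if both $B'$ and $B''$ do.
\end{proposition}

\begin{proof}
Tensoring with bimodules on the left and on the right takes external products to external products. We have
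\[
B'\cong Y\otimes_BB\otimes_BY^\vee\qquad\text{and}\qquad B''\cong B''\otimes_BB\otimes_BB'',
\]
which gives one direction. Conversely, the hypotheses on $B'$ and $B''$ put $Y^\vee\otimes_{B'}B'\otimes_{B'}Y$ and $B''$ in $\langle\mathsf E_B\rangle$. Now use \eqref{eq:triangle}.
\end{proof}

Taking for $Y$ a generator of $\Perf(B)$ shows that the property is Morita invariant.

\begin{definition}
A dg algebra $B$ is \textbf{glued from smooth pieces} if there are thick subcategories
\[
0=\mathsf T_0\subseteq\mathsf T_1\subseteq\dots\subseteq\mathsf T_s=\Perf(B),
\]
each generated by one object, such that every dg quotient $\mathsf T_i/\mathsf T_{i-1}$ admits a fully faithful dg functor to the perfect complexes over some smooth dg algebra.
\end{definition}

\begin{corollary}\label{cor:subquotient}
A dg algebra glued from smooth pieces has an externally built diagonal. In particular, the algebra of Theorem~\ref{thm:main} is not glued from smooth pieces.
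\end{corollary}

\begin{proof}
By the `only if' part of Proposition~\ref{prop:gluing}, the endomorphism dg algebra of a generator of $\mathsf T_i/\mathsf T_{i-1}$ has an externally built diagonal. Now induct on $i$, using the `if' part.
\end{proof}

\begin{example}
The algebra $k[x]/(x^j)$, with $x$ in any degree, has an externally built diagonal: its radical filtration has quotients that are shifts of $k\otimes_kk$. By Proposition~\ref{prop:gluing}, the same holds for any triangular gluing of such algebras along a bimodule. Efimov's proper dg algebra without a smooth and proper resolution \cite{Efimov} is of this form, so it does not have unbounded families.
\end{example}

\subsection{Regular versus smooth}

We end with the positive result.

\begin{theorem}\label{thm:smooth}
A proper dg algebra $B$ over any field is smooth if and only if it is regular and has an externally built diagonal.
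\end{theorem}

\begin{proof}
A smooth dg algebra has an externally built diagonal. If moreover $B$ is proper and $B\in\langle B\otimes_kB\rangle_m$, then every perfect module $M$ lies in $\langle M\otimes_kB\rangle_m\subseteq\langle B\rangle_m$. So $B$ is regular.

Conversely, suppose $\Perf(B)=\langle B\rangle_m$ and $B\in\langle\mathsf E_B\rangle_n$. Form the triangle of bimodules
\[
B\otimes_kB\to B\xrightarrow{\ \varepsilon\ }\Psi\to(B\otimes_kB)[1],
\]
and write $\varepsilon^j\colon B\to\Psi^j$ for the $j$-th tensor power of $\varepsilon$ over $B$. As $B$ is proper, each $\Psi^j$ is perfect as a right module, and so has finite dimensional cohomology. The fibre of $\varepsilon\otimes_B\Psi^j$ is the perfect bimodule $B\otimes_k\Psi^j$. Hence the fibre of each $\varepsilon^j$ is a perfect bimodule. It thus suffices to show that $\varepsilon^{mn}=0$, for then $B$ is a summand of that fibre.

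As a map of right modules, $\varepsilon$ is zero. So the natural transformation $L\otimes_B\varepsilon\otimes_B\Psi^j$ vanishes for $L\in\langle B\rangle_1$. Applying Lemma~\ref{lem:ghost} to the functors $\Hom(Z,-\otimes_B\Psi^j)$, with $Z$ arbitrary, gives $L\otimes_B\varepsilon^m=0$ for all $L\in\Perf(B)$. Every right module is a filtered homotopy colimit of perfect ones. Consequently,
\begin{equation}\label{eq:null}
H^\ast(L\otimes_B\varepsilon^m\otimes_BN)=0
\end{equation}
for every right module $L$ and every left module $N$.

Put $\Theta:=(\Psi^{mn})^\ast$ and consider the homological functors on $D(B^e)$ given by
\[
H_j(\Phi):=H^0\big((\Psi^{jm}\otimes_B\Phi)\otimes_{B^e}\Theta\big),\qquad0\leq j\leq n .
\]
The maps $\Psi^{jm}\otimes_B\varepsilon^m\otimes_B\Phi$ induce natural transformations $H_j\to H_{j+1}$. For $\Phi=N\otimes_kM$ such a transformation is the degree zero part of the map in \eqref{eq:null}, with $L=M\otimes_B\Theta\otimes_B\Psi^{jm}$. So it vanishes. By Lemma~\ref{lem:ghost}, the map $H_0(B)\to H_n(B)$ is zero. Its $k$-linear dual is the map
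\[
\Hom_{D(B^e)}(\Psi^{mn},\Theta^\ast)\to\Hom_{D(B^e)}(B,\Theta^\ast)
\]
given by composition with $\varepsilon^{mn}$. Since $\Psi^{mn}$ has finite dimensional cohomology, the canonical map $\Psi^{mn}\to\Theta^\ast$ is an isomorphism. Therefore $\varepsilon^{mn}=0$.
\end{proof}

\begin{corollary}\label{cor:smooth}
A regular proper dg algebra that is glued from smooth pieces is smooth.
\end{corollary}

\begin{proof}
Combine Corollary~\ref{cor:subquotient} and Theorem~\ref{thm:smooth}.
\end{proof}

\begin{remark}
Over an imperfect field the hypothesis on the diagonal cannot be dropped, since a finite inseparable field extension is regular and proper but not smooth. We do not know whether it can be dropped over a perfect field. By Proposition~\ref{prop:nogenerator} with $G=B$, a counterexample could not have unbounded families.
\end{remark}

\begin{thebibliography}{BVdB03}

\bibitem[Aok21]{Aoki} K.~Aoki, \emph{Quasiexcellence implies strong generation}, J. Reine Angew. Math. \textbf{780} (2021), 133--138.

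\bibitem[Bel03]{Bell} J.~P.~Bell, \emph{Examples in finite Gelfand--Kirillov dimension}, J. Algebra \textbf{263} (2003), 159--175.

\bibitem[Ber78]{Bergman} G.~M.~Bergman, \emph{The diamond lemma for ring theory}, Adv. Math. \textbf{29} (1978), 178--218.

\bibitem[BVdB03]{BVdB} A.~Bondal and M.~Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. \textbf{3} (2003), 1--36.

\bibitem[Coh66]{Cohn} P.~M.~Cohn, \emph{Some remarks on the invariant basis property}, Topology \textbf{5} (1966), 215--228.

\bibitem[Dri04]{Drinfeld} V.~Drinfeld, \emph{DG quotients of DG categories}, J. Algebra \textbf{272} (2004), 643--691.

\bibitem[Efi20]{Efimov} A.~I.~Efimov, \emph{Categorical smooth compactifications and generalized Hodge-to-de Rham degeneration}, Invent. Math. \textbf{222} (2020), 667--694.

\bibitem[KL15]{KL} A.~Kuznetsov and V.~A.~Lunts, \emph{Categorical resolutions of irrational singularities}, Int. Math. Res. Not. (2015), 4536--4625.

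\bibitem[LV12]{LV} J.-L.~Loday and B.~Vallette, \emph{Algebraic operads}, Grundlehren Math. Wiss. 346, Springer, 2012.

\bibitem[Lun10]{Lunts} V.~A.~Lunts, \emph{Categorical resolution of singularities}, J. Algebra \textbf{323} (2010), 2977--3003.

\bibitem[Nee21]{Neeman} A.~Neeman, \emph{Strong generators in $D^{\mathrm{perf}}(X)$ and $D^b_{\mathrm{coh}}(X)$}, Ann. of Math. (2) \textbf{193} (2021), 689--732.

\bibitem[NS09]{NS} P.~Nicol\'as and M.~Saor\'in, \emph{Parametrizing recollement data for triangulated categories}, J. Algebra \textbf{322} (2009), 1220--1250.

\bibitem[Opp09]{Oppermann} S.~Oppermann, \emph{Lower bounds for Auslander's representation dimension}, Duke Math. J. \textbf{148} (2009), 211--249.

\bibitem[Orl16]{Orlov16} D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. \textbf{302} (2016), 59--105.

\bibitem[Orl20]{Orlov20} D.~Orlov, \emph{Finite-dimensional differential graded algebras and their geometric realizations}, Adv. Math. \textbf{366} (2020), 107096.

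\bibitem[Pos11]{Positselski} L.~Positselski, \emph{Two kinds of derived categories, Koszul duality, and comodule-contramodule correspondence}, Mem. Amer. Math. Soc. \textbf{212} (2011), no.~996.

\bibitem[RS22]{RS} T.~Raedschelders and G.~Stevenson, \emph{Proper connective differential graded algebras and their geometric realizations}, Eur. J. Math. \textbf{8} (2022), 574--598.

\bibitem[Rou08]{Rouquier} R.~Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory \textbf{1} (2008), 193--256.

\end{thebibliography}

\end{document}
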